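# Deterministic factorization from identity testing in every characteristic, with unconditional algorithms for sparse polynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bhattacharjee, Kumar, Rai, Ramanathan, Saptharishi and Saraf reduced the factorization of depth-$\Delta$ circuits over $\mathbb Q$ to whitebox polynomial identity testing (PIT) at depth $\Delta+O(1)$. We give a reduction that works over $\mathbb Q$ and over all finite fields, and whose queries add a single product layer. In fixed characteristic this layer can be removed at quasi-polynomial cost, so factoring reduces to PIT at the same depth. As a consequence, sparse polynomials with no bound on individual degree can be factored in deterministic quasi-polynomial time over finite fields of fixed characteristic. For bounded individual degree we obtain polynomial time.

## 1. Introduction

Throughout, $\mathbb F$ is $\mathbb Q$ or a finite field of characteristic $p$. The input $f\in\mathbb F[x_1,\dots,x_n]$ is nonconstant and has total degree at most $d$, where $d\ge2$. It is *$s$-sparse* if it has at most $s$ terms. A circuit has *product-depth* $\Delta$ if it has the form $(\Sigma\Pi)^\Delta\Sigma$, where $\Delta\geq 1$ is a constant.

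Factors are determined up to nonzero scalars. Running times omit a factor polynomial in the bit length of the input constants.

Put $\mathbb K=\mathbb F$ if $|\mathbb F|\ge5nd^3$. Otherwise let $\mathbb K$ be the smallest extension of $\mathbb F$ with at least that many elements. We always write a multiplicity as $e=qe'$, where $q$ is the largest power of $p$ dividing $e$. Over $\mathbb Q$ we set $q=1$.

### Previous results

**Reductions.** Kopparty, Saraf and Shpilka [5] reduced factoring to PIT for general circuits. For constant depth, [2] gave a reduction to blackbox PIT, and [1] gave one to whitebox PIT. The queries in [1] have depth $\Delta+O(1)$, with an unspecified constant that comes from circuits for resultants, Hensel lifts and symmetric functions. The theorem of [1] is proved over $\mathbb Q$, and its authors note an extension to large characteristic. In small characteristic, if $h$ is an irreducible factor of multiplicity $qe'$, then small constant-depth circuits for $h^q$ are known to exist [2, 4].

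**General sparse polynomials.** Von zur Gathen and Kaltofen [6] gave a randomized factoring algorithm in 1985. The best deterministic algorithms take subexponential time and need zero or large characteristic [2, 3]. In quasi-polynomial time one could find the factors of constant total degree [10, 11]. One could also find a list containing the factors of bounded individual degree, possibly with spurious entries [9]. To my knowledge, no subexponential deterministic irreducibility test was known in small characteristic.

**Sparse polynomials of individual degree $\delta$.** The best time for complete factorization is $\operatorname{poly}(n,s^{\delta^2\log n})$ [8], improving on [7]. For constant $\delta$, polynomial time suffices to find the sparse divisors [8]. In characteristic $0$ or greater than $\delta$, it also suffices to find a list of circuits containing all factors, again with spurious entries [9].

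### New results

**Theorem 1 (every characteristic, one extra layer).** There is a deterministic algorithm that takes a circuit for $f$ of size $s$ and product-depth $\Delta$, and uses a whitebox PIT oracle for circuits over $\mathbb K$ of product-depth $\Delta+1$. For each irreducible factor $h$ of $f$ over $\mathbb F$, it outputs the multiplicity $e=qe'$ and a circuit over $\mathbb K$ for $h^q$ of product-depth $\Delta+3$ and size $\operatorname{poly}(s,n,d)$. The time is $\operatorname{poly}(s,n,d)$ over $\mathbb Q$ and $\operatorname{poly}(s,n,d,p)$ over finite fields.

For finite fields put
$$\kappa=(p-1)\lceil\log_p(2d^2+1)\rceil .$$
Thus $\kappa=O(\log d)$ for fixed $p$.

**Theorem 2 (same depth).** Over a finite field, the same output can be computed in time $(snd)^{O(\kappa)}$ with a whitebox PIT oracle for product-depth $\Delta$. Hence, for each fixed $p$ and $\Delta$, this factoring problem and whitebox PIT at product-depth $\Delta$, over finite fields of characteristic $p$, are equivalent under deterministic quasi-polynomial reductions.

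A *read-once oblivious algebraic branching program* (ROABP) of width $s$ is a $1\times1$ matrix product $M_1(x_1)\cdots M_n(x_n)$. Each $M_i$ has at most $s$ rows and columns, and its entries are polynomials in $x_i$. For inputs, these entries have degree at most $d$. An $s$-sparse polynomial has an ROABP of width $s$.

**Theorem 3 (unconditional).** Let $\mathbb F$ be finite, and let $f$ be $s$-sparse or given by an ROABP of width $s$.

1. In deterministic time $\operatorname{poly}(n)\,(sd)^{O(\kappa)}$ one can compute all irreducible factors $h$ of $f$, with multiplicities. Each $h$ itself is given by a circuit over $\mathbb K$ of size $\operatorname{poly}(s,n,d)$, which has constant depth if $f$ is sparse.
2. Given $T$, in deterministic time $\operatorname{poly}(n,T)\,(sd)^{O(\kappa)}$ one can write out, as sums of monomials, exactly those irreducible factors that have at most $T$ terms.

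By doubling $T$, we derandomize the problem of [6] in fixed characteristic with overhead $(sd)^{O(\log d)}$.

**Theorem 4 (bounded individual degree).** Fix $p$ and $\delta$. Let $f$ be $s$-sparse, of individual degree at most $\delta$, over a finite field of characteristic $p$. Its irreducible factors and their multiplicities can be computed in deterministic time $\operatorname{poly}(n,s)$. The factors are given by constant-depth circuits over an extension of degree $O(\log (ns))$.

The exponent $q$ in Theorems 1 and 2 also occurs for general circuits [5], and I remove it only in Theorems 3 and 4. Over $\mathbb Q$ the gain is the weaker oracle. No new unconditional running time is claimed there.

### Method and credit

The algorithm never queries a discriminant or a product of many roots. It needs only sums of terms $UVW^k$, where $U,V,W$ are linear combinations of shifted and scaled copies of $f$. The main new step is a greedy search for a good line that uses only such queries (Lemma 10). In characteristic $p$, the power $W^k$ is a product of at most $\kappa$ Frobenius powers of $W$, and each of these is as simple as $W$.

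Several ingredients come from earlier work. The residue formula is a form of Furstenberg's formula [12], which was brought to this subject in [2]. Lemma 9 is the kernel algorithm of [1]. Recombination by power sums and logarithmic derivatives goes back to Sasaki and coauthors (see [14]) and is also used in [1]. The use of Frobenius on algebraic power series is classical [12, 13].

## 2. Cited algorithms

We use four deterministic algorithms.

- **(T1)** Bivariate polynomials of degree $d$ can be factored in time $\operatorname{poly}(d)$ over $\mathbb Q$ [15], and in time $\operatorname{poly}(d,p)$ over finite fields [16].
- **(T2)** An explicit ROABP can be tested for zero in time polynomial in its number of variables, width and degree [17].
- **(T3)** Over a finite field, a $T$-sparse polynomial of degree at most $d$ can be recovered from evaluations, possibly in an extension field, in time $\operatorname{poly}(n,d,T,p)$ [18].
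- **(T4)** Over a finite field, given an $S$-sparse polynomial of individual degree at most $D$, one can list all its $S$-sparse divisors that are divisible by no variable, in time $\operatorname{poly}(n,D!,S^D,p)$ [8]. This is used only for Theorem 4.

## 3. Algebraic power series

Let $\Omega$ be the algebraic closure of $\mathbb K$, let $\mathfrak m=(x_1,\dots,x_n)$, and put $N=2d^2$. Fix $\Gamma\subseteq\mathbb K$ with $(N+2)d+1$ elements, so that $|\Gamma|>d^3$. Over $\mathbb Q$, take the first nonnegative integers.

Call $A\in\Omega[x,Y]$ *small* if its total degree in $x$ and its degree in $Y$ are both at most $d$. Write $A_Y$ for the derivative in $Y$, and $\partial^{[i]}$ for the $i$th Hasse derivative in the last variable.

A *simple branch* of $A$ is a series $\psi\in\Omega[[x]]$ with $A(x,\psi)=0$ and $A_Y(0,\psi(0))\ne0$. By Hensel's lemma, each simple root of $A(0,Y)$ is the constant term of exactly one power series root of $A$. Uniqueness also holds after a substitution $x=tv$.

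**Lemma 5 (residue formula).** Let $A,B$ be small, and let $\psi$ be a simple branch of $A$ with $\psi(0)=\gamma$. Every homogeneous component of $B(x,\psi)$ of degree at most $N$ is an $\Omega$-linear combination of the polynomials
$$(B\,A_Y\,A^k)(\tau x,\eta),\qquad 0\le k\le N,\quad \tau,\eta\in\Gamma. \tag{1}$$
If $A$ is defined over $\mathbb K$, the coefficients of this combination lie in $\mathbb K(\gamma)$. They are computable in polynomial time from $A(0,Y)$ and the minimal polynomial of $\gamma$.

*Proof.* Work in $\Omega((Y-\gamma))[[x]]$, and let $\operatorname{res}$ extract the coefficient of $(Y-\gamma)^{-1}$. Write $A=(Y-\psi)U$, where $U$ is a unit of $\Omega[[x,Y-\gamma]]$. Then
$$\frac{A_Y}{A}=\frac{U_Y}{U}+\sum_{i\ge0}\frac{(\psi-\gamma)^i}{(Y-\gamma)^{i+1}}.$$
Multiplying by $B$ and using Taylor's formula gives
$$B(x,\psi)=\operatorname{res}\frac{BA_Y}{A}. \tag{2}$$

Put $A_0=A(0,Y)$. Since $A_0-A\equiv0\pmod{\mathfrak m}$,
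$$B(x,\psi)\equiv\sum_{k=0}^N\operatorname{res}\frac{BA_Y(A_0-A)^k}{A_0^{k+1}}\pmod{\mathfrak m^{N+1}}.$$
Expand the binomials. Each $BA_YA^k$ has degree less than $|\Gamma|$ both in $x$ and in $Y$. Interpolation in $Y$ therefore writes the right side as a combination of the polynomials $(BA_YA^k)(x,\eta)$. The coefficients are residues at $\gamma$ of explicit univariate rational functions. Interpolation in $\tau$ then extracts the homogeneous components. ∎

**Lemma 6 (precision).** Let $A\neq0$ and $B$ be small, and let $\psi\in\Omega[[x]]$ satisfy $A(x,\psi)=0$. If $B(x,\psi)\in\mathfrak m^{N+1}$, then $B(x,\psi)=0$.

*Proof.* Let $P$ be an irreducible factor of $A$ with $P(x,\psi)=0$. It has positive degree in $Y$. If $P\nmid B$, then $\operatorname{Res}_Y(P,B)$ is a nonzero polynomial in $x$ of degree at most $2d^2=N$, and it lies in the ideal $(P,B)$. Substituting $Y=\psi$ puts it in $\mathfrak m^{N+1}$, which is impossible. ∎

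**Lemma 7 (specialization).** Let $G\in\Omega[x,y]$ be monic of degree $d$ in $y$ and have total degree $d$. Suppose it has $\nu$ distinct roots in $\overline{\Omega(x)}$. Then every $G(c,y)$ has at most $\nu$ distinct roots. Equality holds outside the zero set of a nonzero polynomial of degree at most $d^3$.

*Proof.* The roots $\rho_1,\dots,\rho_\nu$ are integral over $\Omega[x]$, so evaluation at $c$ extends to them. This proves the first claim.

Let $q_0$ be the largest power of $p$ that is at most $d$, or $1$ in characteristic zero. Each $\rho_i^{q_0}$ is separable over $\Omega(x)$. Hence
$$D=\prod_{i\ne j}(\rho_i^{q_0}-\rho_j^{q_0})$$
is nonzero, separable, Galois invariant and integral, so $D\in\Omega[x]$.

Extend the valuation $-\deg$ to $\overline{\Omega(x)}$. Each $\rho_i$ has degree at most $1$, since otherwise $\rho_i^d$ would dominate all other terms of $G(x,\rho_i)$. Thus $\deg D\le d^3$. Wherever $D(c)\ne0$, the roots stay distinct. ∎

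For $F\in\Omega[x,y]$ and $e=qe'$, write
$$F=\sum_{0\le j<q}y^jF_{q,j}(x,y^q),\qquad
\mathcal B_e(F)=\{\partial^{[i]}F_{q,j}(x,Y):0\le i<e',\ 0\le j<q\}.$$
Every $Y$-coefficient of a member of $\mathcal B_e(F)$ is an integer multiple of a $y$-coefficient of $F$.

**Lemma 8 (multiple roots).**

(a) If $\beta$ is a root of $F(0,y)$ of multiplicity exactly $e=qe'$, then $\beta^q$ is a simple root of $A(0,Y)$ for some $A\in\mathcal B_e(F)$.

(b) For $\chi\in\Omega[[x]]$, the polynomial $(y^q-\chi)^{e'}$ divides $F$ if and only if $B(x,\chi)=0$ for all $B\in\mathcal B_e(F)$. The same holds after substituting $x=tv$, with $\chi\in\Omega[[t]]$.

*Proof.* (a) Write $F(0,y)=(y^q-\beta^q)^{e'}\sum_{j<q}y^jU_j(y^q)$. The sum is nonzero at $\beta$, so $U_j(\beta^q)\ne0$ for some $j$. We have $F_{q,j}(0,Y)=(Y-\beta^q)^{e'}U_j(Y)$, and $e'\neq0$ in $\Omega$. Hence $A=\partial^{[e'-1]}F_{q,j}$ works.

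(b) For any commutative ring $R$, the module $R[y]$ is free over $R[y^q]$ with basis $1,\dots,y^{q-1}$. So the divisibility holds exactly when $(Y-\chi)^{e'}$ divides every $F_{q,j}$. By Taylor's formula, this is the stated vanishing condition. ∎

## 4. The reduction

### 4.1 Queries

A *copy* of $f$ is a polynomial $f(\tau x+c)$ with $\tau\in\mathbb K$ and $c\in\mathbb K^n$. A *basic polynomial* is an explicit $\mathbb K$-linear combination of $1$ and at most $d+1$ copies. A *query* is a polynomial
$$\sum_{i=1}^{\operatorname{poly}(d)}U_iV_iW_i^{k_i},\qquad U_i,V_i,W_i\text{ basic},\quad k_i\le N, \tag{3}$$
possibly with some variables set to constants. All oracle calls will be zero tests of queries.

**Lemma 9 (after [1]).** Given $M=\operatorname{poly}(d)$ queries $E_1,\dots,E_M$, one can compute in polynomial time, using the oracle, a set $\mathcal H\subseteq\Gamma^n$ of size at most $M$ such that no nonzero polynomial in their $\Omega$-span vanishes on all of $\mathcal H$.

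*Proof.* Start with $\mathcal H=\emptyset$. Compute a basis of the space of $c\in\mathbb K^M$ for which $\sum c_iE_i$ vanishes on $\mathcal H$. Test each basis combination with the oracle.

If one is nonzero, fix its variables one at a time to values in $\Gamma$ that keep it nonzero. This is possible because its degree is less than $|\Gamma|$. Add the resulting point to $\mathcal H$ and repeat. The dimension of the space drops each time.

At termination, evaluation on $\mathcal H$ is injective on the $\mathbb K$-span. It remains injective after extending scalars to $\Omega$. ∎

By interpolation, the homogeneous components of $f$ are basic. Applying Lemma 9 to them gives the true degree of $f$ and a point $b_0$ at which the top component is nonzero. For the rest of this section, $d=\deg f$ and $f_d$ is the top component.

For $a,b\in\mathbb K^n$ with $f_d(b)\ne0$, put
$$F(x,y)=\frac{f(a+x+yb)}{f_d(b)},\qquad
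\mathcal A=\{1,Y,\dots,Y^d\}\cup\bigcup_{1\le e\le d}\mathcal B_e(F).$$
Then $F$ is monic of degree $d$ in $y$ and has total degree $d$. All members of $\mathcal A$ are small.

All $y$-coefficients of $F$ are combinations of the same $d+1$ copies of $f$. So for $A,B\in\mathcal A$, the polynomials (1) are queries, and there are $\operatorname{poly}(d)$ of them in total. Let $\mathcal H_{a,b}$ be the set that Lemma 9 computes for them. By Lemma 5 it has the following property.

> **(★)** Let $E$ be an $\Omega$-linear combination of series $B(x,\psi)$, where each $B$ is in $\mathcal A$ and each $\psi$ is a simple branch of a member of $\mathcal A$. Let $i\le N$. If the coefficient of $t^i$ in $E(tv)$ is zero for all $v\in\mathcal H_{a,b}$, then the degree-$i$ component of $E$ is zero.

### 4.2 Finding a good line

Let $\nu(a,b)$ be the number of distinct roots of $f(a+yb)$ in $\Omega$. It can be computed by (T1). Let $r$ be the degree of the product of the distinct irreducible factors of $f$. Whenever $f_d(b)\neq0$ we have $\nu(a,b)\le r$. Call the line $(a,b)$ *good* if $f_d(b)\ne0$ and $\nu(a,b)=r$.

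**Lemma 10 (a local maximum is global).** Let $f_d(b)\ne0$. Suppose that $\nu(a+tv,b)\le\nu(a,b)$ for all $v\in\mathcal H_{a,b}$ and $t\in\Gamma$. Then $\nu(a',b)\le\nu(a,b)$ for all $a'\in\Omega^n$.

*Proof.* Put $\nu=\nu(a,b)$. Let $\beta$ be a root of $F(0,y)$, of multiplicity $e=qe'$. Take $A\in\mathcal B_e(F)$ from Lemma 8(a), and let $\psi_\beta$ be its simple branch with constant term $\beta^q$.

Fix $v\in\mathcal H_{a,b}$. Since $|\Gamma|>d^3$, the hypothesis and Lemma 7 show that $F(tv,y)$ has at most $\nu$ distinct roots over $\overline{\Omega(t)}$. By Hensel's lemma, it splits over $\Omega[[t]]$ into $\nu$ pairwise coprime monic factors, one for each distinct root of $F(0,y)$. Each factor therefore has exactly one distinct root.

The factor belonging to $\beta$ thus has the form
$$(y-\rho)^e=(y^q-\chi)^{e'},\qquad\chi=\rho^q.$$
Its coefficient of $y^{q(e'-1)}$ is $-e'\chi$. Hence $\chi\in\Omega[[t]]$ and $\chi(0)=\beta^q$. By Lemma 8(b), $B(tv,\chi)=0$ for every $B\in\mathcal B_e(F)$. Taking $B=A$ and using uniqueness gives $\chi=\psi_\beta(tv)$.

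So for every $B\in\mathcal B_e(F)$, the series $B(x,\psi_\beta)$ vanishes under $x=tv$ for all $v\in\mathcal H_{a,b}$. By (★) it lies in $\mathfrak m^{N+1}$, and by Lemma 6 it is zero. Lemma 8(b) now gives $(y^q-\psi_\beta)^{e'}\mid F$.

As $\beta$ varies, these monic divisors are pairwise coprime modulo $\mathfrak m$, so their pairwise resultants are units. Their degrees sum to $d$, so their product is $F$. Hence $F$ has exactly $\nu$ distinct roots over $\overline{\Omega(x)}$. Apply Lemma 7 at $x=a'-a$. ∎

For fixed $b$, start at $a=0$. Move to a point $a+tv$ as in the lemma whenever this increases $\nu$, recomputing $\mathcal H_{a,b}$ after each move. After at most $d$ moves, $a$ maximizes $\nu(\cdot,b)$ over $\Omega^n$.

It remains to choose $b$. Consider
$$b(\lambda)=b_0+(\lambda,\lambda^2,\dots,\lambda^n).$$
At most $nd$ values of $\lambda$ give $f_d(b(\lambda))=0$. An irreducible factor $h$ of $f$ over $\Omega$ has a nonzero partial derivative, since otherwise it would be constant or a $p$th power. Its derivative in direction $b(\lambda)$ is
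$$\partial_{b_0}h+\sum_i\lambda^i\partial_ih,$$
which vanishes identically for at most $n$ values of $\lambda$.

Among any $2nd+1$ values of $\lambda$, one therefore avoids all these conditions. For that direction $b$, the polynomials $h(x+yb)$ are irreducible, pairwise nonassociate and separable in $y$. Together they have $r$ distinct roots, so $\max_a\nu(a,b)=r$ by Lemma 7.

Run the greedy search for each of these $2nd+1$ directions that satisfies $f_d(b)\ne0$, and keep the line with the largest $\nu$. This line is good.

### 4.3 Grouping the roots

Fix a good line $(a,b)$. Hensel's lemma, applied to the squarefree part of $F$, gives
$$F=\prod_{j=1}^r(y-\phi_j)^{e_j},\qquad\phi_j\in\Omega[[x]],$$
where the constants $\beta_j=\phi_j(0)$ are distinct.

Let $h$ be an irreducible factor of $f$ over $\mathbb K$, and let $H$ be the scalar multiple of $h(a+x+yb)$ that is monic in $y$. Since $\mathbb K$ is perfect, $H=\prod_{j\in J}(y-\phi_j)$ for some set $J$, which we call the *block* of $h$. The blocks partition $\{1,\dots,r\}$.

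For $j\in J$, the number $e_j$ is the multiplicity $e=qe'$ of $h$. By Lemma 8, the series $\psi_j=\phi_j^q$ is a simple branch of a member of $\mathcal B_e(F)$.

Using (T1), factor $F(0,y)$ and each $F(tv,y)$ with $v\in\mathcal H_{a,b}$ over $\mathbb K$. Form a graph whose vertices are the irreducible factors of $F(0,y)$. Join two vertices if both divide $P(0,y)$ for an irreducible factor $P$ of some $F(tv,y)$. Identify each connected component with the set of indices of its roots.

**Lemma 11.** The connected components are exactly the blocks.

*Proof.* Each $P$ divides $H(tv,y)$ for some $h$. So each component $S$ lies inside the block $J$ of some $h$. Let $m=|J|$, and note that $qm\le d$. For $0\le\ell<m$ put
$$\sigma_\ell=\sum_{j\in S}\psi_j^\ell.$$
This series has coefficients in $\mathbb K$, because $\{\beta_j:j\in S\}$ is Galois stable.

For $v\in\mathcal H_{a,b}$, the product $\prod_{j\in S}(y-\phi_j(tv))$ is a product of irreducible factors of $F(tv,y)$. It is therefore a polynomial of total degree $|S|$. Newton's identities express power sums as weighted homogeneous integer polynomials in the elementary symmetric functions. Hence $\sigma_\ell(tv)$ is a polynomial of degree at most $q\ell$. By (★),
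$$\sigma_\ell\equiv\tilde\sigma_\ell\pmod{\mathfrak m^{N+1}},$$
where $\tilde\sigma_\ell\in\mathbb K[x]$ has degree at most $q\ell$.

Let $G=\prod_{j\in J}(Y-\psi_j)=\sum_i g_iY^{m-i}$. Since $G(x,y^q)=H^q$, we have $g_i\in\mathbb K[x]$ and $\deg g_i\le qi$. Consider
$$R=\sum_{j\in S}\frac{G}{Y-\psi_j}=\sum_{k<m}Y^{m-1-k}\sum_{i+\ell=k}g_i\sigma_\ell.$$
Replacing each $\sigma_\ell$ by $\tilde\sigma_\ell$ gives a small polynomial $\tilde R\in\mathbb K[x,Y]$ with $\tilde R\equiv R\pmod{\mathfrak m^{N+1}}$.

Suppose that $j\in J\setminus S$. Then $R(x,\psi_j)=0$, so Lemma 6 with $A=G$ gives $\tilde R(x,\psi_j)=0$. The minimal polynomial of $\phi_j$ over $\mathbb K(x)$ is $H$, so $H$ divides $\tilde R(x,y^q)$. Thus $\tilde R(x,\psi_i)=0$ for every $i\in J$. But for $i\in S$,
$$\tilde R(0,\beta_i^q)=\prod_{k\in J\setminus\{i\}}(\beta_i^q-\beta_k^q)\ne0.$$
This contradiction shows that $S=J$. ∎

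### 4.4 Building the output circuits

This step makes no oracle calls.

**Lemma 12.** Let $A\in\mathbb K[x,Y]$ be small, with its $Y$-coefficients given by circuits of product-depth $\Delta$. Let $\psi_1,\dots,\psi_m$ be simple branches of $A$ whose constant terms are the roots of a given irreducible polynomial over $\mathbb K$. In polynomial time one can build a circuit over $\mathbb K$ of product-depth $\Delta+2$ for a polynomial of degree at most $md$ that is congruent to $\prod_i\psi_i$ modulo $\mathfrak m^{d+1}$.

*Proof.* Put $\gamma=\psi_1(0)$ and $\mathbb L=\mathbb K(\gamma)$. For $\ell\le m$, Lemma 5 with $B=Y^\ell$ writes the truncation of $\psi_1^\ell$ to degree $d$ as an $\mathbb L$-linear combination of circuits over $\mathbb K$ of product-depth $\Delta+1$. Conjugating the coefficients gives the truncation of $\psi_i^\ell$.

Suppose $\mathbb K=\mathbb Q$. Taking traces of the coefficients gives circuits for the truncations $\pi_\ell$ of $\sum_i\psi_i^\ell$. By Newton's identities, the coefficient of $z^m$ in
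$$\sum_{k=0}^m\frac1{k!}\Bigl(\sum_{\ell=1}^m\frac{(-1)^{\ell-1}}{\ell}\pi_\ell z^\ell\Bigr)^k$$
is a polynomial as required. Extract it by interpolation in $z$. This adds one product layer.

Suppose $\mathbb K$ is finite. Then all conjugates lie in $\mathbb L$. Write the truncation of $\psi_i$ as $C_i(x,\gamma)$, where $C_i\in\mathbb K[x,Z]$ and $\deg_ZC_i<m$. Interpolation at $m^2$ points $z\in\mathbb K$ gives
$$\prod_iC_i(x,\gamma)=\sum_z\alpha_z\prod_iC_i(x,z),\qquad\alpha_z\in\mathbb L.$$
The left side is defined over $\mathbb K$. So we may replace each $\alpha_z$ by its image under a $\mathbb K$-linear map $\mathbb L\to\mathbb K$ that fixes $1$. This also adds one product layer. ∎

For a block $J$ we have $H(x,0)^q=\pm\prod_{j\in J}\psi_j$, which is a polynomial of degree at most $d$. Apply Lemma 12 to each Galois orbit of roots in $J$, finding a suitable $A\in\mathcal B_e(F)$ by trial. Multiply the results, truncate to degree $d$ by interpolation, and substitute $x-a$ for $x$. This gives a scalar multiple of $h^q$ at product-depth $\Delta+3$.

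Finally, suppose $\mathbb K\ne\mathbb F$. The irreducible factors over $\mathbb F$ are the products of the $\operatorname{Gal}(\mathbb K/\mathbb F)$-orbits of those over $\mathbb K$. To identify a conjugate of $h$, conjugate the constants in the circuit for $h^q$ and restrict the result to the good line. Its roots identify the block of the conjugate. Merge the blocks in each orbit and repeat the output construction.

## 5. Proofs of Theorems 1–3

**Proof of Theorem 1.** Section 4 gives the algorithm and proves its correctness. Passing to a copy of $f$, or fixing variables, changes only the bottom sum layer. Linear combinations merge into the top sum layer. So basic polynomials have product-depth $\Delta$, and the queries (3) have product-depth $\Delta+1$.

There are polynomially many steps. The factor $\operatorname{poly}(p)$ comes only from (T1).

Over $\mathbb Q$, choose all interpolation points and all values of $\lambda$ to be small integers. Each base point is a sum of at most $d$ vectors $tv$ with $t\in\Gamma$ and $v\in\Gamma^n$. All linear systems are formed from evaluations at points of polynomial bit length. The remaining work is interpolation, (T1), and truncated series arithmetic in number fields of degree at most $d$. Hence the bit complexity is polynomial. ∎

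The queries and outputs consist of a constant number of layers above copies of $f$. The reduction therefore also applies to formulas, as in [1].

**Proof of Theorem 2.** Write $k\le N$ in base $p$ as $k=\sum_jc_jp^j$. Then
$$W^k=\prod_j\bigl(W^{p^j}\bigr)^{c_j},\qquad\sum_jc_j\le\kappa. \tag{4}$$
A basic polynomial has the form $W=\sum_i\alpha_iP_i$, with at most $s(d+1)+1$ product gates $P_i$. In characteristic $p$,
$$W^{p^j}=\sum_i\alpha_i^{p^j}P_i^{p^j},$$
and $P_i^{p^j}$ is a single product gate with repeated inputs.

So $UVW^k$ is a product of at most $\kappa+2$ such sums. Expand this product and merge adjacent product gates. Each query becomes a circuit of product-depth $\Delta$ and size $(snd)^{O(\kappa)}$.

For the converse, let $y,z$ be new variables. Then $g+yz$ is reducible if and only if $g=0$, as observed in [19]. ∎

**Proof of Theorem 3.**

*Answering the queries.* Consider ROABPs in one fixed variable order. The substitution $x\mapsto\tau x+c$ and the fixing of variables preserve width. Sums add widths. Products multiply widths, by taking Kronecker products of corresponding matrices. Raising to the power $p$ preserves width, because it can be done entry by entry.

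By (4), each query therefore has an explicit ROABP of width $(sd)^{O(\kappa)}$, with entries of degree $\operatorname{poly}(d)$. So (T2) answers all queries within the stated time. We obtain a good line, together with the block $J$ and the multiplicity $e=qe'$ of each irreducible factor $h$ over $\mathbb F$.

*Removing the exponent $q$.* For a point $c$, define a linear map by
$$\Lambda_c(x^\alpha)=c^{\,\alpha\bmod q}\,x^{\,q\lfloor\alpha/q\rfloor},$$
where the operations on $\alpha$ are coordinatewise. It satisfies
$$\Lambda_c(w^qu)=w^q\Lambda_c(u),\qquad(\Lambda_cu)(c)=u(c).$$

Since $\mathbb K$ is finite, for $c\in\mathbb K^n$ we have $\Lambda_cf=g^q$ with $g\in\mathbb K[x]$. The map $\Lambda_c$ acts on each variable separately. Applying it to every matrix entry and then taking entrywise $q$th roots gives an ROABP of width $s$ for $g$. If $f$ is $s$-sparse, so is $g$.

Write $f=h^eu$. Then $g=h^{e'}u_c$, where $u_c^q=\Lambda_cu$. Take $c=a+\lambda b$. For $j\in J$, the value
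$$(\Lambda_{a+\lambda b}u)(a+\beta_jb)$$
is a polynomial in $\lambda$ of degree at most $d$. At $\lambda=\beta_j$ it equals $u(a+\beta_jb)$, which is nonzero because the line is good.

So among any $d^2+1$ values of $\lambda$, one makes every $\beta_j$ with $j\in J$ a root of $g(a+yb)$ of multiplicity exactly $e'$. Find it by univariate computation. For this $\lambda$, every $\phi_j$ with $j\in J$ is a simple branch of
$$A=\partial^{[e'-1]}g(a+x+Yb).$$
Section 4.4, applied to this $A$, gives a circuit for $\prod_{j\in J}\phi_j$, and hence for $h$. It has polynomial size, and it has constant depth when $g$ is sparse. This proves part 1.

*Sparse output.* Run (T3) on the circuit for $h$ with sparsity bound $T$, stopping if it exceeds its time bound. Scale the result so that one coefficient is $1$. Discard it unless it is a nonzero $T$-sparse polynomial $\tilde h\in\mathbb F[x]$ of degree $|J|=\deg h$. If $h$ is $T$-sparse, this recovers $h$.

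To verify a candidate, fix $j\in J$ and put $B=\tilde h(a+x+Yb)$. If $B(x,\phi_j)=0$, then $\tilde h$ and $h$ share a factor, so they are associates. The converse is clear.

By Lemma 6, it suffices to test the components of $B(x,\phi_j)$ of degree at most $N$. Apply Lemma 5 with the above $A$. The polynomial $B$ occurs only to the first power in (1). By (4), each component has an explicit ROABP over $\mathbb K(\beta_j)$ of width $T(sd)^{O(\kappa)}$. Test it with (T2). This proves part 2. ∎

## 6. Bounded individual degree

Write $\operatorname{lc}_y$ for the leading coefficient in the variable $y$.

**Proposition 13.** Let $\mathbb F$ be finite, and let $f\in\mathbb F[x,y]$ be $s$-sparse with individual degree at most $\delta$. Let $Q$ be the least power of $p$ greater than $\delta^2$, and put $\mu=1+(p-1)\log_pQ$. For every divisor $g$ of $f$, the polynomial
$$\hat g=g\cdot\operatorname{lc}_y(f/g)$$
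has at most $s(1+s^\mu)^\delta$ terms.

In particular, for fixed $p$ and $\delta$, all factors of a sparse polynomial that is monic in some variable have $\operatorname{poly}(s)$ terms. The general bound of [7] is $s^{O(\delta^2\log n)}$.

*Proof.* Over $\Omega$, each irreducible factor of $f$ that involves $y$ is a separable polynomial in some $y^{p^t}$. Choose $a\in\Omega^n$ at which $\operatorname{lc}_yf$, the discriminants of these separable polynomials, and the pairwise resultants of the factors are all nonzero. Hensel's lemma gives
$$f=\operatorname{lc}_y(f)\prod_j(y^{q_j}-\psi_j)^{e_j'},\qquad\psi_j\in\Omega[[x-a]].$$
Here $q_j\le\delta$ is a power of $p$, we have $p\nmid e_j'$, and different $j$ give different roots at $x=a$.

By Lemma 8, centred at $a$, each $\psi_j$ is a simple branch of a polynomial $A$ that involves at most $s$ monomials in the original variables $x$. Let
$$I=\bigl((x_i-a_i)^Q\bigr)_i=(x_i^Q-a_i^Q)_i.$$
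Then $A^Q\equiv A(a,Y)^Q\pmod I$. So (2) with $B=Y$ gives
$$\psi_j\equiv\operatorname{res}\frac{YA_YA^{Q-1}}{A(a,Y)^Q}\pmod I.$$
Since $A^{Q-1}=\prod_{0\le i<\log_pQ}(A^{p^i})^{p-1}$, the right side is a polynomial with at most $s^\mu$ terms.

Let $q_0$ be the largest power of $p$ that is at most $\delta$. For some integers $c_j\ge0$ with $\sum c_j=\deg_yg\le\delta$,
$$\hat g^{\,q_0}=\operatorname{lc}_y(f)^{q_0}\prod_j\bigl(y^{q_0}-\psi_j^{q_0/q_j}\bigr)^{c_j}.$$
Frobenius preserves the number of terms. Hence $\hat g^{\,q_0}$ is congruent modulo $I$ to a polynomial with at most $s(1+s^\mu)^\delta$ terms.

Reduce this polynomial by the rules $x_i^Q\mapsto a_i^Q$. This does not increase the number of terms. The result is $\hat g^{\,q_0}$ itself, because $\Omega[[x-a]]/I=\Omega[x]/I$ and $\hat g^{\,q_0}$ has individual degree at most $\delta^2<Q$. Finally, $\hat g$ has as many terms as $\hat g^{\,q_0}$. ∎

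**Proof of Theorem 4.** As in [7], we recurse on leading coefficients. Put $f^{(0)}=f$ and $f^{(i)}=\operatorname{lc}_{x_i}f^{(i-1)}$. All of these are $s$-sparse, and $f^{(n)}$ is constant.

By downward induction on $i$, we compute the following data for each irreducible factor $w$ of $f^{(i)}$.

- A variable $x_k$ that occurs in $w$, and an explicit polynomial $G_w=wc$ with $c$ free of $x_k$. It has $\operatorname{poly}(s)$ terms and individual degree at most $2\delta$.
- An expression for $w$, up to a scalar, as a product of fractions $G/\operatorname{lc}_{x_j}G$. Here each $G\in\mathbb F[x_j,\dots,x_n]$ involves $x_j$ and obeys the same bounds.

The lexicographic leading monomial of each fraction is a positive power of one variable. So such a product has at most $n\delta$ fractions.

The first item lets us compute the multiplicity $\operatorname{ord}_w(E)$ of $w$ in any explicit sparse polynomial $E$ of individual degree at most $2\delta$. By Gauss's lemma, it suffices to test divisibility by powers of $G_w$ using pseudo-division in $x_k$. This takes $O_\delta(1)$ arithmetic operations on sparse polynomials, and hence polynomial time.

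Suppose the data are known for $f^{(i)}$. An irreducible factor of $f^{(i-1)}$ that is free of $x_i$ divides $f^{(i)}$. We find these factors by computing $\operatorname{ord}_w(f^{(i-1)})$ for each known $w$.

Now let $h$ be an irreducible factor of $f^{(i-1)}$ that involves $x_i$. The polynomial $h\cdot\operatorname{lc}_{x_i}(f^{(i-1)}/h)$ divides $f^{(i-1)}f^{(i)}$. By Proposition 13 it has at most $S$ terms, where
$$S=\max\{s^2,\ s(1+s^\mu)^\delta\}.$$
Apply (T4) to $f^{(i-1)}f^{(i)}$ with this $S$ and $D=2\delta$. Add $x_i$ to the list if it divides $f^{(i-1)}$.

In $\mathbb F(x_{i+1},\dots,x_n)[x_i]$, every entry of the list divides $f^{(i-1)}$, and every irreducible divisor occurs up to a unit. Using pseudo-division, keep one representative of each class of entries of positive degree that is minimal under divisibility.

Each retained entry is $G=hc$, where $h$ is an irreducible factor involving $x_i$ and $c$ is free of $x_i$. The content of $f^{(i-1)}$ in $x_i$ divides $f^{(i)}$, so every irreducible factor of $c$ divides $f^{(i)}$. Also, $\operatorname{lc}_{x_i}h$ divides $f^{(i)}$. Therefore, up to a scalar,
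$$h=\frac{G}{\operatorname{lc}_{x_i}G}\prod_{w}w^{\operatorname{ord}_w(\operatorname{lc}_{x_i}G)-\operatorname{ord}_w(G)},$$
where $w$ runs over the irreducible factors of $f^{(i)}$. The exponents equal $\operatorname{ord}_w(\operatorname{lc}_{x_i}h)$, so they are nonnegative. With $G_h=G$, this completes the induction. The bound $S$ is the same at every level, so the total time is polynomial. The multiplicities in $f$ are the numbers $\operatorname{ord}_h(f)$.

We now have each irreducible factor of $f$ as $h=U/W$, where $U$ and $W$ are products of at most $n\delta$ explicit sparse polynomials. Fix variables one at a time, in an extension of degree $O(\log(ns))$ if necessary, to find a point $a$ at which all the sparse factors of $W$ are nonzero. Then $h(a+x)$ is the truncation to degree $n\delta$ of
$$\frac{U(a+x)}{W(a)}\sum_{k=0}^{n\delta}\Bigl(1-\frac{W(a+x)}{W(a)}\Bigr)^k.$$
Truncating by interpolation and shifting back gives a division-free circuit for $h$ of constant depth and polynomial size. ∎
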